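\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\db}{\bar d}
\newcommand{\cW}{\mathcal W}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\crds}{$r$CDS}

\begin{document}
\title{A near-polynomial approximation scheme for connected $r$-domination in planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Connected $r$-dominating set asks for a cheapest connected set of vertices that comes within distance $r$ of every vertex. In planar graphs, approximation schemes are known for small $r$. We give a deterministic $(1+\eps)$-approximation that runs in time $n^{O((\log\log n)^3/\eps)}$ when $r$ is part of the input, with arbitrary vertex weights and edge lengths. The result holds for arbitrary monotone penalties on the distances to the solution, and for tours in place of connected sets. As a consequence, TSP with pairwise disjoint polygonal neighborhoods in the plane has an approximation scheme with the same running time, with no fatness assumption.
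\end{abstract}

\section{Introduction}

Borradaile and Le~\cite{BL} showed that $r$-dominating set and connected $r$-dominating set (\crds) can be solved in time $O^*((2r+1)^{\mathrm{tw}})$ and $O^*((2r+2)^{\mathrm{tw}})$ in graphs of treewidth $\mathrm{tw}$. Such dynamic programs lead to approximation schemes in planar graphs only for small $r$, and they asked whether $r$-domination has a PTAS for arbitrary $r$. Without the connectivity constraint there has been much progress: an efficient bicriteria scheme~\cite{FKS}, a local-search PTAS for unit weights~\cite{FL}, and, for general weights, a quasi-polynomial scheme~\cite{PLW} and a polynomial-time constant-factor approximation~\cite{BC}. With the connectivity constraint, PTASes are known for unit weights and constant $r$~\cite{DH,FLRS}, and for general weights and $r=1$~\cite{CCKMM}. For unbounded $r$ we know of no published approximation scheme, even with unit weights and quasi-polynomial time.

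\subsection{Generalization to arbitrary radius}

We give such a scheme, with an exponent polynomial in $\log\log n$. It falls short of a PTAS, whose existence we leave open. Throughout, $\eps\in(0,1)$ is fixed, and running times omit factors polynomial in the input length.

\begin{center}
\begin{tabular}{r|c|c}
Planar problem & Published PTAS for & This paper: $1+\eps$ for\\ \hline
\crds, unit weights & constant $r$~\cite{DH,FLRS} & all $r$\\
\crds, vertex weights & $r=1$~\cite{CCKMM} & all $r$\\
Group Steiner tree & groups on distinct faces~\cite{BDHM} & balls; disjoint connected groups\\
TSP with disjoint regions & fat regions~\cite{Mit07} & all simple polygons
\end{tabular}
\end{center}

\paragraph{Connected $r$-dominating set}
Let $G=(V,E)$ be a connected planar graph with $n$ vertices, vertex weights $w\ge0$ and edge lengths $\ell>0$. Weights and lengths are unrelated. We write $\ell(v,S)$ for the distance from $v$ to a set $S$.

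\begin{theorem}\label{thm:cds}
Given $G,w,\ell$ and $r$, a connected $r$-dominating set of weight at most $1+\eps$ times the minimum can be found deterministically in time $n^{O((\log\log n)^3/\eps)}$.
\end{theorem}

\noindent We prove a more general statement. Give each vertex $v$ a nondecreasing penalty function $f_v$ with values in $[0,\infty]$, and let $f(S)=\sum_v f_v(\ell(v,S))$. Theorem~\ref{thm:cds} is the case in which $f_v$ is $0$ up to $r$ and $\infty$ beyond. Other choices give vertex-dependent radii, prize-collecting versions and connection costs.

\begin{theorem}\label{thm:main}
In time $n^{O((\log\log n)^3/\eps)}$ one can deterministically find a nonempty connected set $S$ such that $w(S)+f(S)\le(1+\eps)w(O)+f(O)$ for every nonempty connected set $O$.
\end{theorem}

\noindent The proof rests on a decomposition theorem, stated in Section~\ref{sec:spokes} and proved in Sections~\ref{sec:cut} and~\ref{sec:phases}. The dynamic program that uses it is in Appendix~\ref{app:dp}.

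\paragraph{Tours and neighborhoods}
The same decomposition handles closed walks. We prove the following in Appendix~\ref{app:tours}.

\begin{theorem}\label{thm:tour}
Given edge costs $c\ge0$, one can find, in the same time, a closed walk $C$ such that $c(C)+f(V(C))\le(1+\eps)c(C^*)+f(V(C^*))$ for every closed walk $C^*$.
\end{theorem}

\begin{corollary}\label{cor:groups}
The following have deterministic $(1+\eps)$-approximations in time $n^{O((\log\log n)^3/\eps)}$:
\begin{enumerate}
\item[(a)] vertex-weighted group Steiner tree and edge-weighted group TSP in planar graphs, when the groups are pairwise disjoint and connected;
\item[(b)] Euclidean TSP with neighborhoods, for pairwise disjoint simple polygons with $n$ vertices in total.
\end{enumerate}
\end{corollary}

\noindent The best published guarantee that we know for (b) is a constant factor~\cite{Mit10}.

\subsection{Motivation and techniques}

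For large $r$, \crds\ joins two difficulties. It contains node-weighted planar Steiner tree, whose best published ratio is $2.4$~\cite{BY}: attach an edge of length $r$ and a prohibitively heavy leaf to each terminal. Its covering constraints are also nonlocal, since one ball can cross many alternative routes that the solution might take.

We use a recursion on separators of the unknown solution, as in~\cite{AW,PLW}, built from the Voronoi diagrams of Marx and Pilipczuk~\cite{MP}. A recursion of depth $\log n$ can lose only an $\eps/\log n$ fraction per level, so its separators need about $\log n/\eps$ pieces. Naming each piece with $\log n$ bits gives quasi-polynomial time. Our contribution is to name a whole subproblem with $O(\log n\,(\log\log n)^3/\eps)$ bits.

To do so, we replace vertices of the solution by nearby net points. A net point is named by its rank near a previously named vertex, and the lengths of these names telescope over scales. We then find separators that contain only $O(1)$ pieces that must be named explicitly, apart from those whose names they have paid for, and that use long names rarely.

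Telescoping of ball growth is a familiar idea in metric embeddings~\cite{FRT,KLMN}. The separator argument follows Lipton and Tarjan~\cite{LT}, with vertex costs as in~\cite{Dji} and level cycles as in~\cite{HN}. Names refer to earlier levels in the pattern of a Fenwick tree~\cite{Fen}. Other spanner-free approaches to planar network design, for problems without our distance constraints, are due to Cohen-Addad~\cite{CA} and Le~\cite{Le}.

\section{Spokes and Regions}\label{sec:spokes}

By Appendix~\ref{app:notation} we may assume the following. The graph $G$ is plane and loopless, and every face is a triangle. Weights are positive integers or $\infty$. The set $O$ is connected, contains a known vertex $\rho$, and has $w(O)\le n^3$. Finally, $n$ is large and $1/\eps\le\log n$. Put
\[
B=\lceil C\log n\,(\log\log n)^2/\eps\rceil
\]
for a large constant $C$, so that $\log B=\Theta(\log\log n)$. Let $\Lambda$ be the least power of two that is at least $2\log n$.

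Let $d(u,v)$ be the least weight of a path from $u$ to $v$, not counting $u$. Let $\db(u,v)=w(u)+d(u,v)$, which is symmetric. Both satisfy the triangle inequality. We fix an order on the vertices, edges and faces. For each vertex we fix one shortest-path tree for $\ell$ and one for $d$.

\paragraph{Sites}
A \emph{site} is a pair $(z,s)$, with \emph{origin} $z$, \emph{radius} $s\ge0$ and \emph{ball} $\{v:d(z,v)\le s\}$. Take a nonempty set of sites, and let $A$ be the union of their balls.

The \emph{anchor} $a(v)$ of a vertex $v$ is the vertex of $A$ nearest to $v$ under $\ell$. The \emph{site of $v$} is the site $(z,s)$ minimizing $d(z,a(v))-s$. Ties are broken by the order of vertices and by the lexicographic order of sites. The \emph{root path} of $v$ goes to $a(v)$ in the $\ell$-tree of $a(v)$, and then to $z$ in the $d$-tree of $z$. This second part is the \emph{wall} of $v$.

\begin{observation}\label{obs:vor}
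\begin{enumerate}
\item[(a)] If $u$ lies on the root path of $v$, then $u$ has the same site as $v$, and its root path is the rest of the root path of $v$. In particular, the vertices with a given site form a connected set.
\item[(b)] The site and root path of $v$ do not change when other sites are deleted.
\item[(c)] If $u$ lies on the root path of $v$ and $W$ is the wall of $v$, then $\ell(u,W)\le\ell(u,A)$.
\end{enumerate}
\end{observation}
\begin{proof}
If $u$ precedes $a(v)$, a better anchor for $u$ would be a better anchor for $v$. If $u$ is on the wall, it lies in $A$ and is its own anchor, and a better site at $u$ would be a better site at $a(v)$. This gives (a) and (c). For (b), the anchor lies in the ball of the site of $v$, so both minimizers survive.
\end{proof}

\paragraph{Spokes}
A \emph{region} $R$ is a connected set of vertices. Its \emph{holes} are the components of $G-R$. The \emph{spoke} starting at $v\in R$ has a \emph{body}, which is the longest initial segment of the root path of $v$ inside $R$. It also has the wall, anchor, origin and radius of $v$. We may replace the wall by a single vertex; that vertex is then the origin and anchor, and the radius is $0$.

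The body, wall and anchor of any spoke are determined by $O(1)$ vertices. We call this $O(\Lambda)$-bit description the \emph{explicit code}. A spoke with wall $W$ is \emph{sealed} if
\[
\ell(u,W)\le\ell(u,O)\qquad\text{for every $u$ in its body.}
\]
The wall of a sealed spoke contains every vertex of $O$ in its body. A spoke may also have a \emph{contact}, which is a vertex of $O\cap R$.

\paragraph{Cuts}
A \emph{cut} of $R$ is a list of spokes, all obtained from one set of sites. Let $X$ be the union of their bodies. The \emph{subregions} are the components of $G[R\setminus X]$. Each vertex of $X$ is \emph{owned} by the first spoke whose body contains it.

A \emph{decomposition} starts by cutting $V$ with the \emph{root spoke}, whose body and wall are $\{\rho\}$. It continues by cutting subregions. A spoke made at a proper ancestor of $R$ is \emph{present} at $R$ if it owns a neighbor of $R$ or its contact lies in $R$. The next facts follow from Observation~\ref{obs:vor}(a) and induction.

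\begin{observation}\label{obs:present}
The sets owned by spokes are pairwise disjoint, and each is connected or empty. Every neighbor of $R$ is owned by a spoke present at $R$. Hence $R$ is a component of $G$ minus the bodies of these spokes. A spoke present at a subregion of $R$ is present at $R$ or made at $R$.
\end{observation}

Apart from the root spoke, each spoke that we make at $R$ will be of one of three kinds. Here $z$ is its origin and $s$ its radius.
\begin{description}
\item[Attached.] It has no contact, and $z$ lies in the wall of a spoke present at $R$.
\item[Centered.] Its contact is $z$.
\item[Tethered.] Its contact $u$ satisfies $\db(z,u)\le s$.
\end{description}

\paragraph{Configurations}
A \emph{configuration} is a pair $(U,\cW)$, where $U\subseteq V$ and $\cW$ is a list of $O(B)$ walls. Let $\cW(R)$ list the walls of the spokes present at $R$. If $R$ is cut, let $\cW^*(R)$ also include the walls of the new spokes, and order the subregions $R_1,\dots,R_t$ by their first vertices. The configurations \emph{of the decomposition} are
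\[
(R,\cW(R))\qquad\text{and}\qquad(X\cup R_1\cup\dots\cup R_i,\ \cW^*(R)),\quad 0\le i\le t.
\]

\begin{theorem}\label{thm:dec}
Without knowing $O$, one can compute in time $2^{O(B\log\log n)}$ a family $\mathcal F$ of configurations with the following property. For every $O$ as above there is a decomposition such that:
\begin{enumerate}
\item[(a)] every spoke is sealed, and every spoke except the root spoke is of one of the three kinds;
\item[(b)] no final region meets $O$;
\item[(c)] the radii of all spokes sum to at most $\eps\, w(O)/4$;
\item[(d)] all its configurations belong to $\mathcal F$.
\end{enumerate}
\end{theorem}

\section{Cutting a Region}\label{sec:cut}

In this section we construct one cut. Fix a region $R\not\ni\rho$ with at most $h_0$ holes, where $h_0$ is a constant chosen below. Assume that all spokes present at $R$ are sealed.

The \emph{depth} of $x\in O\cap R$ is the least weight of a path in $G[O]$ from $O\setminus R$ to $x$, not counting the first vertex. Depths do not increase in subregions, and the depth of $x$ is at least $w(x)$. Suppose that all depths are at most $\Delta$, and put
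\[
\tau=\Delta/B^4,\qquad\theta=\Delta/B^6.
\]
Call $x$ \emph{deep} if its depth exceeds $\tau$. Call it \emph{heavy} if $w(x)>\theta$, and \emph{light} otherwise.

Section~\ref{sec:phases} supplies each deep vertex $x$ with a \emph{hub} $z(x)$ and a \emph{rate} $\lambda(x)\in[\log B,\Lambda]$ that have these properties.
\begin{itemize}
\item If $x$ is heavy, then $z(x)=x$ and $\lambda(x)=\Lambda$.
\item If $x$ is light, then $\db(z(x),x)\le2\theta$.
\item The vertex $z(x)$ has a code of $O(\lambda(x))$ bits.
\end{itemize}
Codes are read by a decoder that knows $\Delta$ and a reference list, also supplied in Section~\ref{sec:phases}. Define
\[
\Phi(R)=\sum_{x\text{ deep in }R}w(x)\lambda(x),\qquad
\sigma=\frac{\tau+\min\{\Phi(R)/B,\Delta\}}{B}.
\]
Note that $\theta\le\sigma$ and $\tau\le\sigma B\le2\Delta$.

\paragraph{Outer and inner sites}
For each $o\in O\setminus R$ we take an \emph{outer site} with origin $o$. Its radius is $2\sigma B$ if $o$ is a neighbor of $R$, and $0$ otherwise. The outer balls cover $O\setminus R$ and all vertices of depth at most $2\sigma B$. \emph{Inner sites} cover the rest of $O$.

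\begin{lemma}\label{lem:sites}
There is a set of inner sites whose balls cover all vertices of depth greater than $2\sigma B$, with the following properties. Each site $(z,s)$ has a \emph{cost} $c\le2\Lambda$ that is a power of two, a radius $s\in[4\sigma c,8\sigma c)$, and a code of $O(c)$ bits. It has a contact $u\in O\cap R$ with $u=z$ or $\db(z,u)\le s$. The costs satisfy $\sum c^2\le8B^2$.
\end{lemma}
\begin{proof}
If $\Phi(R)/B\ge\Delta$, there is nothing to cover. So assume $\sigma\ge\Phi(R)/B^2$. Take a rooted forest on $O\cap R$ formed by paths that realize the depths. Repeat the following while some vertex of depth greater than $2\sigma B$ remains.

Let $x$ be a remaining vertex of greatest depth. Walk up from $x$. Stop at the first vertex $y$ at which the weight $\omega$ of the walk is at least $\sigma$ times the least rate on the walk. Put $\omega'=\omega-w(y)$. Since the walk did not stop earlier,
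\begin{equation}\label{eq:walk}
\omega'<\sigma\lambda(u')\le\sigma\Lambda\qquad\text{for every $u'\ne y$ on the walk.}
\end{equation}
Thus each vertex reached has depth greater than $2\sigma B-\sigma\Lambda\ge\tau$, and its rate is defined. The walk stops at a root of the forest at the latest, because there $\omega$ is the depth of $x$.

We create one site as follows.
\begin{itemize}
\item If $w(y)\ge\sigma\Lambda$, its origin and contact are $y$, and $c=\Lambda$.
\item Otherwise, let $u$ be a vertex of least rate on the walk. The origin is $z(u)$, the contact is $u$, and $c$ is the least power of two that is at least $\omega/\sigma$. Then $\lambda(u)\le c\le2\Lambda$.
\end{itemize}
The radius $s$ is the power of two in $[4\sigma c,8\sigma c)$. The decoder has $O(\log B)$ candidates for $s$, so the site has a code of $O(c)$ bits. The condition on the contact holds because $2\theta\le s$.

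Each remaining descendant $v$ of $y$ has $d(y,v)\le\omega'$, by the choice of $x$. In the first case this is at most $s$. In the second, $d(z(u),v)\le2\theta+\omega+\omega'\le4\omega\le s$. So the ball covers the remaining subtree of $y$, and we delete this subtree. In particular, the walks are pairwise disjoint.

In the first case $y$ is heavy, and $\sigma c^2\le w(y)\lambda(y)$. In the second case $w(y)\le\sigma\lambda(y)$, whether $y$ is heavy or light. With~\eqref{eq:walk}, this gives
\[
\sigma c^2\le\frac{4\omega^2}{\sigma}\le\frac{8(\omega'^2+w(y)^2)}{\sigma}\le8\sum_{v\text{ on the walk}}w(v)\lambda(v).
\]
Summing over the walks, $\sum c^2\le8\Phi(R)/\sigma\le8B^2$.
\end{proof}

We use the root paths of the outer and inner sites together. All radii are at most $2\sigma B\le4\Delta$. Since $O\subseteq A$, every spoke is sealed by Observation~\ref{obs:vor}(c). A spoke of an inner site takes the contact of that site, and is centered or tethered. A spoke of an outer site whose origin is a neighbor of $R$ is attached, by Observation~\ref{obs:present}.

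There remain spokes of outer sites $(o,0)$. The root path of such a spoke is an $\ell$-shortest path to $o$. Let $u'$ be its first vertex outside $R$. The owner of $u'$ is present and sealed, so its wall has a vertex $y$ with $\ell(u',y)\le\ell(u',o)$. We replace the wall $\{o\}$ by $\{y\}$. For $u$ in the body we have $\ell(u,y)\le\ell(u,o)=\ell(u,A)$. So the spoke is still sealed, and it is now attached.

\paragraph{Cells}
The \emph{cell} of an inner site consists of the vertices with that site whose root paths stay in $R$. It has the cost of the site, and we discard it if it is empty. The cell of a hole consists of the hole and the vertices of $R$ whose root paths first leave $R$ into that hole. It has cost $\Lambda$.

The cells partition $V$, and their squared costs sum to $O(B^2)$. Each cell has a spanning tree made of root paths and, in the case of a hole, a spanning tree of the hole.

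An edge between two cells is \emph{pinned} if it lies on a face that meets three different cells. If two adjacent cells have no such edge between them, we pin the first edge between them. The \emph{price} of a pinned edge is the largest cost among the two or three cells involved.

\begin{lemma}\label{lem:pin}
A spoke starting at an end of a pinned edge of price $p$ has a code of $O(p)$ bits.
\end{lemma}
\begin{proof}
If the cell of a hole is involved, use the explicit code. Otherwise give the codes of the two or three sites. By Observation~\ref{obs:vor}(b), the root path can be computed from these sites alone once its first vertex is known. The body is the whole root path. It remains to identify the edge.

Three sites partition $V$ into three connected sets. At most two faces meet all three sets, since three such faces would yield a $K_{3,3}$ minor in a planar graph. So $O(1)$ further bits suffice.

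In the case of two cells, every face contains zero or two of the edges between them. These edges therefore form a nonempty edge cut of $G$. It is contained in the cut between the two parts of the partition defined by the two sites alone. Both parts are connected, so that cut is minimal, and the two cuts are equal. Its first edge can thus be computed.
\end{proof}

\paragraph{Clusters}
A cheap cell may be surrounded by edges of high price. To account for this, each cell that has a strictly costlier neighbor points to a costliest neighbor. A \emph{cluster} is a component of the forest of pointers. Its cost is that of its costliest cell. We join the trees of its cells by one pinned edge for each pointer, obtaining a spanning tree of the cluster.

\begin{observation}\label{obs:cluster}
The squared costs of the clusters sum to $O(B^2)$. A pinned edge with an end in a cluster $Y$ has price at most $c(Y)$. The pinned edges on any path in the tree of $Y$ have total price at most $4c(Y)$.
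\end{observation}
\begin{proof}
The first claim is immediate. A neighbor of a cell costs no more than that cell or the cell it points to, which gives the second. For the same reason, the edge of a pointer has the price of the cell pointed to. A tree path uses two chains of pointers, and costs at least double along a chain.
\end{proof}

\begin{lemma}\label{lem:sep}
For every $\nu:V\to\mathbb R_{\ge0}$ there is a union $Q$ of at most five paths and cycles such that:
\begin{enumerate}
\item[(a)] every component of $G-Q$ has weight at most $\nu(V)/2$;
\item[(b)] $Q\cap R$ induces $O(1)$ components;
\item[(c)] $Q\cap R$ is covered by the bodies of spokes that start on $Q$ and have total code length $O(B)$ and total radius $O(\sigma B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $\nu(V)>0$ and fix a vertex $v_0$. For a cluster $Y$, let $\dist(Y)$ be the least cost of a path of clusters from the cluster of $v_0$ to $Y$, counting both ends. Take a tree of such paths and realize its edges by pinned edges. With the trees of the clusters, this gives a spanning tree $T$ of $G$.

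There is a face $F$ such that deleting the paths $P_1,P_2,P_3$ of $T$ from $v_0$ to the corners of $F$ leaves components of weight at most $\nu(V)/2$. Indeed, the duals of the edges outside $T$ form a tree. Orient each of them toward a side of its fundamental cycle that strictly contains more than half of the weight, if there is such a side. Any face with no outgoing edge will do.

\emph{Levels.} At level $t$, call a cluster $Y$ and its vertices \emph{low} if $\dist(Y)<t$, \emph{high} if $\dist(Y)-c(Y)>t$, and \emph{middle} otherwise. No low vertex is adjacent to a high one. The integral over $t$ of the cost of the middle clusters is $\sum c(Y)^2=O(B^2)$. So for each $k\ge1$ there is a level $t_k\in[kB,(k+1)B]$ whose middle clusters have total cost $O(B)$. At each of these levels $v_0$ is low. Let $K$ be the largest index at which all corners of $F$ are high, or $0$ if there is none.

\emph{Level cycles.} Fix $1\le k\le K$. Let $Z$ be the set of edges that lie on exactly one face with a high corner. Then $Z$ is an even subgraph, and it crosses a dual path from $F$ to a face at $v_0$ an odd number of times. Both ends of an edge of $Z$ are middle. If they lie in different clusters, the edge is pinned.

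Contract the trees of the clusters, and split the remaining edges of $Z$ into cycles, allowing loops. Lift each cycle back to $G$ along these trees. The lifts sum to $Z$ modulo $2$, because the difference is an even subgraph of a forest. So one lift $C_k$ separates $F$ from $v_0$. It uses only middle clusters, each along one tree path. All its other edges are pinned, unless it comes from a loop.

\emph{The separator.} Let $U_k$ be the set of vertices strictly on the side of $C_k$ that contains $F$. Put $U_0=V$, $t_0=0$ and $U_{K+1}=C_0=C_{K+1}=\emptyset$. Choose $k$ with
\[
\nu(U_k)>\nu(V)/2\ge\nu(U_{k+1}).
\]
Obtain $P_i'$ from $P_i$ by removing the vertices that are low at $t_k$ and, if $k<K$, those that are high at $t_{k+1}$. Let $Q=C_k\cup C_{k+1}\cup P_1'\cup P_2'\cup P_3'$.

Suppose that a component of $G-Q$ has more than half of the weight. Then it lies in $U_k$, avoids $U_{k+1}$, and contains a vertex $u$ of some $P_i\setminus P_i'$. If $u$ is low at $t_k$, then so is $P_i$ from $v_0$ to $u$, and hence $u\notin U_k$. If $u$ is high at $t_{k+1}$, then so is $P_i$ from $u$ to $F$, and hence $u\in U_{k+1}$. Both cases are contradictions, which proves (a).

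Along $P_i$, the intervals $[\dist(Y)-c(Y),\dist(Y)]$ are consecutive. Those of $P_i'$ lie within $O(\Lambda)$ of $[t_k,t_{k+1}]$. This holds for $k=K$ too, since some corner of $F$ is not high at $t_{K+1}$. So the clusters of $Q$ have total cost $O(B)$. By Observation~\ref{obs:cluster}, the pinned edges that join its tree paths have total price $O(B)$.

Break each of the five paths and cycles at the edges outside the trees of the cells. Each yields at most one piece per cell, and a piece meets a hole in at most one subpath. This proves (b).

Start a spoke at each end of a piece that lies in $R$. The bodies cover $Q\cap R$. All but $O(1)$ of these spokes start at pinned edges, so Lemma~\ref{lem:pin} bounds the total code length by $O(B)$. A spoke that starts in an inner cell of cost $c$ has radius less than $8\sigma c$. Only $O(1)$ spokes start in cells of holes, and each has radius at most $2\sigma B$. This proves (c).
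\end{proof}

\paragraph{Forgetting spokes}
We also need cuts after which few of the earlier spokes are present. The next lemma expresses this by vertex weights.

\begin{lemma}\label{lem:forget}
Give the spokes present at $R$ integer weights in $[0,\gamma_{\max}]$, with total $\gamma$. There is a weight function $\nu$ on $R$, of total at most $3\gamma$, with the following property. If $X\subseteq R$ induces $O(1)$ components and $R'$ is a component of $G[R\setminus X]$, then those of these spokes that own a neighbor of $R'$ or have their contact in $R'$ weigh at most $\nu(R')+O(\gamma_{\max})$.
\end{lemma}
\begin{proof}
By summing over thresholds, it suffices to consider a set of $b$ spokes of weight $1$. Put one unit of $\nu$ on each contact in $R$.

Let $H$ be a hole. Both $H$ and $G-H$ are connected, so the edges between $H$ and $R$ form a cycle of the dual. This orders them cyclically. Two disjoint connected sets on the same side of this cycle cannot meet its edges in an alternating pattern $1,2,1,2$.

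Label each edge whose end in $H$ is owned by one of the $b$ spokes with that spoke. The labels have no alternating pattern. By the Davenport--Schinzel bound of order two~\cite{SA}, a sequence of this kind on $m$ symbols has at most $2m$ maximal runs. So there are at most $2b$ runs over all holes. For each run, put one unit of $\nu$ on the end in $R$ of its first edge.

Suppose that a run has an edge to $R'$, but its first edge does not go to $R'$. Consecutive edges of the cycle share a triangle, so their ends in $R$ are equal or adjacent. Hence, within the span of the run, an edge to $X$ is immediately followed by an edge to $R'$. Each component of $G[X]$ occurs at most once in this way around $H$, as it would otherwise alternate with $R'$. So only $O(1)$ runs are of this kind.
\end{proof}

\begin{lemma}\label{lem:cut}
For a suitable constant $h_0$, and any two weightings as in Lemma~\ref{lem:forget}, the region $R$ has a cut by sealed spokes of the three kinds such that:
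\begin{enumerate}
\item[(a)] the total code length is $O(B)$, the total radius is $O(\tau+\min\{\Phi(R)/B,\Delta\})$, and every radius is at most $4\Delta$;
\item[(b)] every subregion $R'$ has $\Phi(R')\le\Phi(R)/2$ and at most $h_0$ holes;
\item[(c)] in each weighting, the earlier spokes present at $R'$ weigh at most $\gamma/2+O(\gamma_{\max})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use four weight functions: $w\lambda$ on the deep vertices, one unit on a vertex of each hole, and the two functions from Lemma~\ref{lem:forget}. For each, apply Lemma~\ref{lem:sep} in three rounds, restricting the weights to each component that still has more than an eighth of the total. The number of applications is an absolute constant. Take all the resulting spokes as the cut. This gives (a), (c) and the bound on $\Phi$.

Let $Q^+$ be the union of all the separators and all the bodies. It avoids $R'$ and has at most $\kappa$ components, where $\kappa$ does not depend on $h_0$. A hole of $R'$ that avoids $Q^+$ contains an old hole lying in the same component of $G-Q^+$ as $R'$. So $R'$ has at most $\kappa+h_0/8$ holes. Take $h_0=2\kappa$.
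\end{proof}

\section{The Decomposition}\label{sec:phases}

In this section we prove Theorem~\ref{thm:dec}. For every integer $j$ put $\Delta_j=n^3/B^{2(j-1)}$. Let $D$ be least with $\Delta_{D+1}<1$, so that $D=O(\log n/\log B)$. Phase $0$ makes the root spoke. Each resulting region has one hole, and all depths are at most $\Delta_1$.

\paragraph{A phase}
Phase $j\in\{1,\dots,D\}$ uses Section~\ref{sec:cut} with $\Delta=\Delta_j$, so $\tau=\Delta_{j+2}$ and $\theta=\Delta_{j+3}$. Hubs and rates are fixed at the start of the phase. A spoke is \emph{old} if it was made in an earlier phase.

We cut a region $R$ by Lemma~\ref{lem:cut} as long as $\Phi(R)>\Delta_{j+1}/2$ or more than $C_0$ old spokes are present. The first weighting counts the old spokes. The second gives each spoke of phase $j$ its code length, which is $O(\Lambda)$. We choose the constant $C_0\ge3$ so that a number of old spokes above $C_0$ shrinks by a factor of at least $4/3$ in each cut. The phase therefore terminates.

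\begin{observation}\label{obs:phase}
The spokes of phase $j$ that are present at a region have total code length $O(B)$. Every region has $O(B)$ present spokes. At the end of phase $j$, each region has at most $C_0$ old spokes, and all depths are at most $\Delta_{j+1}$.
\end{observation}
\begin{proof}
A cut takes total code length $L$ to at most $L/2+O(B)$. This gives the first claim, and the stopping rule then gives the bounds on the number of spokes. On a path realizing a depth, the vertices that are not deep weigh at most $\tau$, and the others weigh at most $\Phi(R)$. Finally, $\tau+\Delta_{j+1}/2\le\Delta_{j+1}$.
\end{proof}

Weights are at least $1$, so no region meets $O$ after phase $D$. This proves parts (a) and (b) of Theorem~\ref{thm:dec}, once hubs and rates are defined.

\paragraph{References}
Let $p(j)$ be $j$ with its lowest nonzero binary digit set to zero. The \emph{reference list} of a region in phase $j$ consists of the anchors of the spokes present at its ancestor at the end of phase $p(j)$.

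Say that $x\in O$ is \emph{active} in phase $j$ if it is deep at the start of that phase. In that case, let $i(x,j)$ be the last phase $i<p(j)$ in which $x$ is active, or $0$ if there is none.

\begin{lemma}\label{lem:anchor}
If $x$ is active in phase $j$ and $i=i(x,j)$, then the reference list contains a vertex $a$ with $\db(a,x)\le6\Delta_i$.
\end{lemma}
\begin{proof}
Let $R$ be the region of $x$ at the end of phase $p=p(j)$. A path realizing the depth of $x$ starts at a neighbor $o\in O$ of $R$, and $d(o,x)\le\Delta_{p+1}\le\Delta_i$. The owner of $o$ is present at $R$, and its wall contains $o$.

We claim that this owner was made in phase $i$ or later. This is trivial if $i=0$. Otherwise $\Delta_{p+1}\le\Delta_{i+2}$, whereas the depth of $x$ exceeded $\Delta_{i+2}$ at the start of phase $i$. So $o$ was then still in the region of $x$.

It follows that $w(o)\le\Delta_i$ and that the owner has radius at most $4\Delta_i$. Its anchor $a$ satisfies $\db(a,o)\le5\Delta_i$.
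\end{proof}

\paragraph{Hubs and rates}
Let $\beta(v,s)=\{u:\db(v,u)\le s\}$. For phase $j$, order the vertices of weight at most $\theta$ by decreasing $|\beta(v,\theta)|$. Select a vertex if its set $\beta(v,\theta)$ is disjoint from those of the vertices already selected. This \emph{net} does not depend on $O$.

For a light active vertex $x$, let $z(x)$ be the first net vertex $z$ for which $\beta(z,\theta)$ meets $\beta(x,\theta)$. Then $\db(z(x),x)\le2\theta$ and $|\beta(z(x),\theta)|\ge|\beta(x,\theta)|$. With $i=i(x,j)$, define the rate
\[
\lambda_j(x)=\log B+\log\frac{|\beta(x,\Delta_{i-1})|}{|\beta(x,\Delta_{j+3})|}\in[\log B,\Lambda].
\]
For a heavy active vertex, $z(x)=x$ is named explicitly and $\lambda_j(x)=\Lambda$.

\begin{lemma}\label{lem:hub}
Given the reference list, $z(x)$ has a code of $O(\lambda_j(x))$ bits.
\end{lemma}
\begin{proof}
Assume that $x$ is light. Give $i$ and the position of the vertex $a$ of Lemma~\ref{lem:anchor} in the list. This takes $O(\log B)$ bits. Then give, in a self-delimiting code, the rank of $z(x)$ among the net vertices in $\beta(a,7\Delta_i)$, taken in order of selection.

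Each such net vertex $z'$ up to and including $z(x)$ has $|\beta(z',\theta)|\ge|\beta(x,\theta)|$. These sets are pairwise disjoint and lie in $\beta(x,14\Delta_i)\subseteq\beta(x,\Delta_{i-1})$. So the rank is at most $2^{\lambda_j(x)}$.
\end{proof}

\begin{lemma}\label{lem:rates}
For every $x\in O$, the sum of $\lambda_j(x)$ over the phases in which $x$ is active is $O(\log n\log\log n)$.
\end{lemma}
\begin{proof}
If $x$ is active and heavy in phase $j$, then $\Delta_{j+3}<w(x)\le\Delta_j$. This happens in at most three phases. The terms $\log B$ contribute $D\log B=O(\log n)$.

For the rest, let $g(k)=\log|\beta(x,\Delta_k)|$ whenever $\Delta_k\ge w(x)$. This is nonincreasing in $k$ and lies in $[0,\log n]$. Phase $j$ contributes the differences $g(k)-g(k+1)$ for $i(x,j)-1\le k\le j+2$. We show that each $k$ occurs $O(\log D)$ times.

At most four of the phases in which $k$ occurs have $j\le k+1$. For the others, let $k^*$ be the first phase at least $k+2$ in which $x$ is active. Then $k^*\le j$. Since $i(x,j)\le k+1<k^*$, we also have $k^*\ge p(j)$. The intervals $[p(j),j]$ with a given length are pairwise disjoint, and there are at most $1+\log D$ lengths.
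\end{proof}

\paragraph{The total radius}
We now prove part (c). Let $\Phi_j$ be the sum of $\Phi(R)$ over the regions at the start of phase $j$. Let $N_j$ be the number of cuts in that phase. By Lemma~\ref{lem:rates},
\begin{equation}\label{eq:phi}
\sum_j\Phi_j=O(\log n\log\log n)\,w(O).
\end{equation}

Consider first the cuts of phase $j$ with $\Phi(R)>\Delta_{j+1}/2$. Those with $\Phi(R)\in(2^k,2^{k+1}]$ are made in disjoint regions, because each cut halves $\Phi$. There are at most $\Phi_j/2^k$ of them. Summing over $k$, there are $O(\Phi_j/\Delta_{j+1})$ such cuts, and their terms $\min\{\Phi(R)/B,\Delta_j\}$ sum to $O(\Phi_j\log B/B)$.

Every other cut is made with more than $C_0$ old spokes present. Such cuts occur only in the first $O(\log B)$ levels of the recursion within the phase. Regions at one level are disjoint, so the terms $\Phi(R)/B$ again sum to $O(\Phi_j\log B/B)$.

To count these cuts, let $M$ be the number of spokes made before phase $j$. If there is such a cut at all, then $M=O(B)\sum_{1\le i<j}N_i$. At one level, at most $M$ regions contain the contact of an old spoke. Each of the other regions in question is adjacent to at least three sets owned by old spokes. Contracting the regions and the owned sets gives a bipartite planar graph, so there are at most $2M$ of these regions. Therefore
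\[
N_j\le O(\Phi_j/\Delta_{j+1})+O(B\log B)\sum_{1\le i<j}N_i.
\]
Multiply by $\Delta_{j+2}$ and sum over $j$. Since $\Delta_j$ falls by a factor of $B^2$ per phase,
\[
\sum_j\Delta_{j+2}N_j\le O(B^{-2})\sum_j\Phi_j+O\!\left(\frac{\log B}{B}\right)\sum_i\Delta_{i+2}N_i.
\]
The last term is absorbed by the left side. By Lemma~\ref{lem:cut}(a) and~\eqref{eq:phi}, the total radius is
\[
O\!\left(\frac{\log B}{B}\right)\sum_j\Phi_j=O(\eps/C)\,w(O).
\]
This is at most $\eps\,w(O)/4$ for large $C$.

\paragraph{The family of configurations}
It remains to prove part (d). We describe the spokes present at a region at the end of phase $j$ recursively. First describe the spokes present at its ancestor at the end of phase $p(j)$; this determines the reference list. Then give the codes of the present spokes of phase $j$, and explicit codes for the at most $C_0$ old ones. By Observation~\ref{obs:phase}, each step takes $O(B)$ bits. The sequence $j,p(j),p(p(j)),\dots$ reaches $0$ within $1+\log D$ steps. So the description has $O(B\log\log n)$ bits.

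A configuration that arises during phase $j$ is determined by:
\begin{itemize}
\item $j$, and the descriptions at the ends of phases $j-1$ and $p(j)$;
\item the subset of old spokes still present;
\item the codes of the present spokes of phase $j$ and of the new cut, if there is one;
\item a vertex of $R$, which determines $R$ by Observation~\ref{obs:present}, and the number of subregions included.
\end{itemize}
This is again $O(B\log\log n)$ bits. The configurations of phase $0$ are determined by the number of subregions included.

The decoder runs in polynomial time and does not use $O$. We let $\mathcal F$ consist of the configurations decoded from all strings of this length, discarding malformed ones and those with a wall of infinite weight. This completes the proof of Theorem~\ref{thm:dec}.\qed

\appendix
\section{Notation and Normalization}\label{app:notation}

Logarithms are binary. Each $f_v$ is given by its rational or infinite values at the distances from $v$ to the other vertices and at $0$. Instances whose size is bounded in terms of $\eps$ are solved by exhaustive search.

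For Theorem~\ref{thm:main}, we try every vertex $\rho$ as the heaviest vertex of $O$, and return the best solution found. If $w(\rho)=0$, the component of zero-weight vertices containing $\rho$ is at least as good as $O$.

Otherwise put $q=\eps\,w(\rho)/n$. Replace $w(v)$ by $\lfloor w(v)/q\rfloor+1$, and divide the penalties by $q$. In units of $q$, no weight decreases, and $w(O)$ grows by a factor of at most $1+\eps$. The new weight of $O$ is at most $n(n/\eps+1)\le n^3$.

Finally, put a new vertex in each face and join it to every corner of that face. New vertices have infinite weight and zero penalty. New edges are longer than all old edges together. Every face is now a triangle, and the number of vertices has at most tripled. Distances between old vertices are unchanged, and so are the connected sets of finite weight. Rescaling $\eps$ absorbs the rounding.

\section{Algorithm for Connected $r$-dominating Set}\label{app:dp}

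In this appendix we derive Theorem~\ref{thm:main}, and hence Theorem~\ref{thm:cds}, from Theorem~\ref{thm:dec}.

The table has an entry $(U,\cW,\pi)$ for each $(U,\cW)\in\mathcal F$ and each partition $\pi$ of the list $\cW$. Equal walls at different positions of a list are treated as different. Write $Y(\cW)$ for the union of the walls. The value of an entry is the least value obtainable by the following rules.

\begin{description}
\item[Start.] If $\pi$ is discrete, we may take the value $\sum_{v\in U}f_v(\ell(v,Y(\cW)))$.
\item[Connect.] Merge the classes of two walls, and add the least weight of a vertex set that connects them.
\item[Join.] Take entries $(U,\cW,\pi)$ and $(U',\cW',\pi')$, with $U\cap U'=\emptyset$ and $\cW'$ identified with a sublist of $\cW$. Form $(U\cup U',\cW,\pi\vee\pi')$ and add the two values.
\item[Forget.] Restrict to a sublist $\cW'$ that meets every class, and add $w(Y(\cW)\setminus Y(\cW'))$.
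\end{description}

\paragraph{Running time}
Lists have $O(B)$ members. So there are $2^{O(B\log\log n)}$ entries and applications of rules. No rule produces a value below its inputs. Hence the least values are found by repeating all rules as many times as there are entries. The total time is $2^{O(B\log\log n)}=n^{O((\log\log n)^3/\eps)}$.

\paragraph{Correctness invariant}
An entry of finite value $\alpha$ comes with a set $S'$ such that:
\begin{itemize}
\item every component of $G[S'\cup Y(\cW)]$ contains a wall of $\cW$;
\item walls in one class of $\pi$ lie in one component;
\item $w(S')+\sum_{v\in U}f_v(\ell(v,S'\cup Y(\cW)))\le\alpha$.
\end{itemize}
Start uses $S'=\emptyset$. Connect adds the connecting set, Join takes the union, and Forget adds the forgotten vertices. Each preserves the invariant, since penalties are monotone. The entry for $V$ with the single wall $\{\rho\}$ therefore gives a connected set $S$ with $w(S)+f(S)\le\alpha+w(\rho)$.

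\begin{lemma}\label{lem:dp}
This entry satisfies $\alpha+w(\rho)\le(1+\eps)w(O)+f(O)$.
\end{lemma}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:dec}. Every vertex of $O$ has an owner and lies in the wall of its owner. Define a graph $\Gamma$ on the spokes, with three kinds of edges.
\begin{enumerate}
\item For each edge of $G[O]$, join the owners of its ends.
\item Join each centered or tethered spoke to the owner of its contact.
\item Join each attached spoke to a spoke that was present when it was made and whose wall contains its origin.
\end{enumerate}
The graph $\Gamma$ is connected, because $O$ is.

The two ends of each edge of $\Gamma$ appear together in some list $\cW^*(R)$. For the first kind, the spoke owning the vertex removed first stays present until the other vertex is removed. For the second kind, a spoke stays present until its contact is removed. The third kind is immediate. Assign each edge to one such region $R$.

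We apply the rules from the bottom up. At a final region $R$, use Start on $(R,\cW(R))$. At a region that is cut, use Start on $(X,\cW^*(R))$, Connect for the edges assigned to $R$, and Join for the subregions in order. Then, unless $R=V$, use Forget to pass to $\cW(R)$.

By Observation~\ref{obs:present}, the partition just before Forget records connectivity by the edges assigned at or below $R$. Each class meets $\cW(R)$. Otherwise its component would consist of spokes made at or below $R$. It would then be a component of $\Gamma$ that misses the root spoke. So Forget is legal.

Each vertex $v$ occurs in exactly one Start, where it pays at most $f_v(\ell(v,O))$. If $v$ is in a body, this holds because the spoke is sealed. If $v$ is in a final region, a shortest path from $v$ to $O$ passes through a neighbor of that region, whose owner is present and sealed.

Connect is free except for the edge from a tethered spoke to the owner of its contact. That edge costs at most the radius. Forget pays for the walls made at $R$. Without its origin, a wall weighs at most its radius. The origin of an attached spoke lies in $Y(\cW(R))$ and is free. The origin of a tethered spoke weighs at most its radius.

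It remains to count the origins of centered spokes. Such an origin $z$ is a vertex of $O\cap R$, so $z\ne\rho$. Once it has been used, its spoke is present at every later region that contains $z$. So it is paid for at most once in this role. In total, $\alpha$ is at most $f(O)+w(O)-w(\rho)$ plus three times the total radius.
\end{proof}

\section{Algorithm for Tours}\label{app:tours}

\paragraph{Proof of Theorem~\ref{thm:tour}}
We may assume that $G$ is simple and that $C^*$ uses each edge at most twice, so it has at most $6n$ steps. If $c(C^*)=0$, a walk around a component of the zero-cost edges is as good. Otherwise guess the costliest edge $e^*$ of $C^*$. Let $\rho$ be one of its ends, and put $q=\eps\,c(e^*)/(6n)$.

Subdivide every edge by a vertex of infinite weight, splitting its length in half. Parallel to each edge $e$ with $c(e)\le c(e^*)$, add a path of $\lfloor c(e)/q\rfloor+1$ very long edges. All other vertices have weight $1$, and new vertices have zero penalty. Divide the penalties by $q$ and triangulate as in Appendix~\ref{app:notation}. The new graph has polynomial size.

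The walk $C^*$ becomes a closed walk with $m\le(1+\eps)c(C^*)/q$ steps. Conversely, a closed walk through $\rho$ on vertices of finite weight gives a closed walk in $G$ that visits the same old vertices and costs at most $q$ per step. Apply Theorem~\ref{thm:dec} to the vertex set $O$ of the image of $C^*$. Then $w(O)\le m$.

We add a parity bit for each wall to the table, and change the rules as follows. Start sets all bits to zero. Connect buys a path with the fewest edges between the two walls, avoiding infinite weights, and flips both bits. It may be applied to walls of the same class. Join adds bits modulo $2$. Forget drops only walls with bit zero, and pays twice their number of edges.

In the final entry, each wall is a path that carries an even number of ends of bought paths. For the wall $\{\rho\}$ this follows from the others. Taking each edge of a wall once or twice therefore makes all degrees even. The result is a connected Eulerian multigraph containing all the walls, and its cost is at most the value of the entry.

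For the upper bound, follow the proof of Lemma~\ref{lem:dp}. Use one Connect, of cost at most $1$, for each step of the walk between vertices with different owners. Use two Connects for each edge of $\Gamma$ of the second or third kind. Every spoke takes part in an even number of Connects, since the walk is closed. A wall has at most as many edges as its radius, and so does the path to a contact. The total is at most $m+f(O)$ plus four times the total radius, which is at most $(1+\eps)m+f(O)$. Rescaling $\eps$ finishes the proof.\qed

\paragraph{Proof of Corollary~\ref{cor:groups}}
For (a), give length $1$ to the edges inside a group and length $n$ to all others. Each group is then the ball of radius $n-1$ around any of its vertices. Give one vertex of each group an infinite penalty beyond this radius, and apply Theorem~\ref{thm:main} or~\ref{thm:tour}.

For (b), assume that there are at least two polygons and that coordinates are rational. Let an optimal tour have length $L$. It meets an edge $e_i$ of each polygon. We first show that some tour of length $(1+O(\eps))L$ passes within distance $O(L/\eps)$ of a polygon vertex.

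Suppose that the optimal tour is farther than $10L/\eps$ from all ends of the edges $e_i$. These edges are pairwise disjoint and pass within $L/2$ of a common point, so their directions differ by $O(\eps)$. Take $e_1$ to be horizontal. Near the tour, the edges are ordered vertically. The tour meets both the lowest and the highest. So a vertical segment of length at most $(1+O(\eps))L/2$ joins these two edges and meets every $e_i$. Slide it horizontally, in a direction in which its length does not grow, until it contains an end of some $e_i$. Traversed twice, it is the required tour.

Guess this polygon vertex, and guess $L$ within a factor of two. On every polygon edge, mark rational points at spacing $\Theta(\eps L/n)$ within distance $O(L/\eps)$ of the vertex. Moving each visit of the tour to a nearest mark on its edge adds $O(\eps L)$ to the length.

Form the plane arrangement of the polygon edges and all segments between marks. It has polynomial size. Use Euclidean lengths, rounded up within a factor $1+\eps$, as costs. The vertices on the boundary of each polygon form a connected group, and these groups are disjoint. Part (a) now gives a tour of length $(1+O(\eps))L$.\qed

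\begin{thebibliography}{99}\small
\bibitem{AW} A. Adamaszek and A. Wiese. Approximation schemes for maximum weight independent set of rectangles. FOCS 2013.
\bibitem{BDHM} M. Bateni, E. Demaine, M. Hajiaghayi and D. Marx. A PTAS for planar group Steiner tree via spanner bootstrapping and prize collecting. STOC 2016.
\bibitem{BY} P. Berman and G. Yaroslavtsev. Primal-dual approximation algorithms for node-weighted network design in planar graphs. APPROX 2012.
\bibitem{BL} G. Borradaile and H. Le. Optimal dynamic program for $r$-domination problems over tree decompositions. IPEC 2016.
\bibitem{BC} R. Browne and H.-C. Chang. Single-criteria metric $r$-dominating set problem via minor-preserving support. arXiv:2604.00219.
\bibitem{CA} V. Cohen-Addad. Bypassing the surface embedding: approximation schemes for network design in minor-free metrics. STOC 2022.
\bibitem{CCKMM} V. Cohen-Addad, \'E. Colin de Verdi\`ere, P. Klein, C. Mathieu and D. Meierfrankenfeld. Approximating connectivity domination in weighted bounded-genus graphs. STOC 2016.
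\bibitem{DH} E. Demaine and M. Hajiaghayi. Bidimensionality: new connections between FPT algorithms and PTASs. SODA 2005.
\bibitem{Dji} H. Djidjev. Partitioning planar graphs with vertex costs: algorithms and applications. Algorithmica 28, 2000.
\bibitem{FRT} J. Fakcharoenphol, S. Rao and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. JCSS 69, 2004.
\bibitem{Fen} P. Fenwick. A new data structure for cumulative frequency tables. Software: Practice and Experience 24, 1994.
\bibitem{FL} A. Filtser and H. Le. Clan embeddings into trees, and low treewidth graphs. STOC 2021.
\bibitem{FLRS} F. Fomin, D. Lokshtanov, V. Raman and S. Saurabh. Bidimensionality and EPTAS. SODA 2011.
\bibitem{FKS} E. Fox-Epstein, P. Klein and A. Schild. Embedding planar graphs into low-treewidth graphs with applications to efficient approximation schemes for metric problems. SODA 2019.
\bibitem{HN} S. Har-Peled and A. Nayyeri. A simple algorithm for computing a cycle separator. arXiv preprint, 2017.
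\bibitem{KLMN} R. Krauthgamer, J. Lee, M. Mendel and A. Naor. Measured descent: a new embedding method for finite metrics. GAFA 15, 2005.
\bibitem{Le} H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\eps)$. arXiv:2611.31072.
\bibitem{LT} R. Lipton and R. Tarjan. A separator theorem for planar graphs. SIAM J. Appl. Math. 36, 1979.
\bibitem{MP} D. Marx and Mi. Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. ESA 2015.
\bibitem{Mit07} J. Mitchell. A PTAS for TSP with neighborhoods among fat regions in the plane. SODA 2007.
\bibitem{Mit10} J. Mitchell. A constant-factor approximation algorithm for TSP with pairwise-disjoint connected neighborhoods in the plane. SoCG 2010.
\bibitem{PLW} Mi. Pilipczuk, E. J. van Leeuwen and A. Wiese. Quasi-polynomial time approximation schemes for packing and covering problems in planar graphs. arXiv:1807.07626.
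\bibitem{SA} M. Sharir and P. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.
\end{thebibliography}
\end{document}
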